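\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\tu}{\tilde u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Asymptotic stability of negative Hartree ions]{Asymptotic stability of negative ions and dynamical ionization for the Hartree equation}
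\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the time-dependent Hartree equation for an atom of nuclear charge $Z$, with finite-energy data and no symmetry. We prove that every ground state of mass $N>Z$ is asymptotically stable, with no spectral hypothesis. This includes the ion of maximal mass $N_c$, whose eigenvalue lies at the edge of the continuous spectrum. In particular, every solution of nearly minimal energy, whatever its mass, converges locally to a ground state. This proves a conjecture of Lenzmann and Lewin for these data. An excess charge $\eps$ above $N_c$ is shown to have lifetime $\exp((c+o(1))/\sqrt\eps)$, with the exact constant $c$. Finally, for arbitrary data, the charge in any fixed ball is asymptotically at most $2Z$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
The subject of this paper is the long-time behavior of the Hartree equation on $\R^3$,
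\begin{equation}\label{eq}
i\partial_tu=H[u]u,\qquad H[u]:=-\Delta+\Phi[u],\qquad \Phi[u]:=-\frac Z{|x|}+\frac1{|x|}*|u|^2 .
\end{equation}
It describes a cloud of charge, or mass, $\|u\|_{L^2}^2$ around a nucleus of charge $Z>0$. Every datum in $H^1(\R^3)$ generates a unique global solution that is bounded in $H^1$ \cite{CG,Caz}. The flow conserves the mass and the energy
\[
\cE(u)=\int|\nabla u|^2-Z\int\frac{|u|^2}{|x|}+\frac12D(|u|^2),\qquad D(\sigma):=\iint\frac{\sigma(x)\sigma(y)}{|x-y|}\,dx\,dy .
\]

The ground states are well understood \cite{BBL,L81,BL}. There is a critical mass $N_c\in(Z,2Z)$ such that $\cE$ has a minimizer of mass $N>0$ if and only if $N\le N_c$. Numerically $N_c\approx1.21Z$ \cite{Bau}. Up to a phase, the minimizer is a unique positive radial function $Q_N$, and
\[
(H[Q_N]+\omega_N)Q_N=0,\qquad \omega_N>0\ \text{ for }N<N_c,\qquad\omega_{N_c}=0 .
\]
The \emph{maximal ion} $Q_{N_c}$ minimizes $\cE$ over all of $H^1$. For a \emph{negative ion}, that is for $N>Z$, the operator $H[Q_N]$ behaves at infinity like the repulsive Coulomb Hamiltonian $-\Delta+q/|x|$ with $q=N-Z$.

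Much less is known about the dynamics. Lenzmann and Lewin \cite{LL} conjectured that every weak limit point of a solution as $t\to\infty$ is a stationary state. An atom would then expel all the charge it cannot bind and come to rest. We prove this near every negative ion. The distance to $Q_N$ is measured by the conserved quantity
\begin{equation}\label{F}
\begin{split}
\cF_N(u):={}&\cE(u)-\cE(Q_N)+\omega_N\big(\|u\|_{L^2}^2-N\big)\\
={}&\la u,(H[Q_N]+\omega_N)u\ra+\tfrac12D(|u|^2-Q_N^2)\ \ge0 .
\end{split}
\end{equation}

\begin{theorem}\label{thm.main}
Let $Z<N\le N_c$. There are $\eps_0,C>0$ such that the following holds. If $u$ is an $H^1$ solution of \eqref{eq} with $\cF_N(u(0))\le\eps^2\le\eps_0^2$, then there are a mass $N_+\in(Z,N_c]$ with $|N_+-N|\le C\eps$ and a real function $\gamma$ such that
\[
e^{i\gamma(t)}u(t)\longrightarrow Q_{N_+}\qquad\text{as }t\to\infty,
\]
weakly in $H^1(\R^3)$ and strongly in $L^p_{\rm loc}(\R^3)$ for $2\le p<6$.
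\end{theorem}

Since $\cF_N(u)\les\|u-Q_N\|_{H^1}^2$ near $Q_N$, the theorem covers an $H^1$ neighborhood of each negative ion. For $N=N_c$ the hypothesis reads $\cE(u(0))\le\min\cE+\eps^2$ and places no upper bound on the mass. All such solutions retain at most the sharp amount $N_c$ of charge.

Charge in excess of $N_c$ has to tunnel through the Coulomb barrier, so the relaxation can be very slow. The next theorem gives its time scale.

\begin{theorem}\label{thm.life}
The limit $\kappa:=\lim_{N\uparrow N_c}(N_c-N)/\omega_N$ exists in $(0,\infty)$. Fix $C_0>0$ and $\vartheta\in(0,1)$. Let $u_\eps$ be solutions with
\[
\|u_\eps(0)\|_{L^2}^2=N_c+\eps,\qquad\|u_\eps(0)-Q_{N_c}\|_{H^1}\le C_0\eps ,
\]
and let $T_\eps$ be the first positive time at which $\int_{|x|\le\eps^{-1/2}}|u_\eps|^2=N_c+\vartheta\eps$. Then $T_\eps$ is finite for small $\eps$, and
\[
\lim_{\eps\downarrow0}\sqrt\eps\,\log T_\eps=\pi(N_c-Z)\sqrt{\kappa/\vartheta}.
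\]
\end{theorem}

Our last result holds for all data.

\begin{theorem}\label{thm.2Z}
Every $H^1$ solution of \eqref{eq} satisfies
\[
\limsup_{t\to\infty}\int_{|x|\le R}|u(t,x)|^2\,dx\le2Z\qquad\text{for all }R>0 .
\]
\end{theorem}

The full conjecture remains open. In particular, we do not treat the ground states with $N\le Z$. The convergence in Theorem \ref{thm.main} is local in space, as in the conjecture, and we do not describe the outgoing radiation.

\subsection{Prior work}
The closest work is \cite{LL}, where it is shown that
\[
\limsup_{T\to\infty}\frac1T\int_0^T\int_{|x|\le R}|u|^2\,dx\,dt\le4Z,
\]
with $2Z$ in place of $4Z$ for radial solutions. Theorem \ref{thm.2Z} removes the time average and reaches, without symmetry, the constant in Lieb's stationary bound \cite{L84}.

Orbital stability of Hartree ground states goes back to Cazenave and Lions \cite{CL}. Asymptotic stability of Schr\"odinger ground states in three dimensions is usually proved either for small solitons or under hypotheses on the linearized operator, and for short-range interactions; see for instance \cite{SW,Cuc}. The states $Q_N$ are neither small nor explicit, and both the linearization and the nonlinearity are of long range. To our knowledge, no ground state of \eqref{eq} with $N>Z$ was known to be asymptotically stable, even under radial perturbations.

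For the linear operator $-\Delta+q/|x|$ with $q>0$, Mizutani \cite{Miz} proved Strichartz estimates. Black, Toprak, Vergara and Zou \cite{BTVZ} proved $t^{-3/2}$ decay for radial data, with a view to the Hartree equation, and their paper is the starting point of this one. The spectral measure they compute at energy $\sigma^2$ contains the factor $[e^{\pi q/\sigma}-1]^{-1}$. This is Gamow's penetration factor \cite{Gam}, and Theorem \ref{thm.life} shows that it governs the nonlinear problem, with $\sigma^2=\vartheta\eps/\kappa$. We do not use these dispersive estimates. For the attractive Coulomb operator see \cite{GJZ}. Modified scattering for Hartree equations is studied in \cite{HN} and, with singular external potentials, in \cite{Xie}.

\subsection{Overview of the proof}
The first ingredient is a virial estimate with a moving radius. As in the $N$-body theory of Graf and Derezi\'nski \cite{Graf,Der}, the multiplier comes from a function that is convex in space and time jointly. It shows that weak limit points carry almost no radial momentum at large distances. For Theorem \ref{thm.2Z} we use the multiplier of \cite{LL} and write the repulsion in terms of the Maxwell stress, which has a pointwise sign. For negative ions, the same estimate forces limit points to decay rapidly.

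The second ingredient is that the linearization at $Q_N$ has no nonzero eigenvalue, embedded or not. In the radial sector, the perturbation of the enclosed charge solves a fourth order ODE. We exclude decaying solutions by a sign argument, part of which is in the spirit of \cite{LN}. In the other sectors a virial identity suffices, because of the scale-invariant bounds
\[
r^3\partial_r\Phi[Q_N]<4,\qquad 4\pi r^4Q_N^2<27/2 .
\]
We derive these by hand from the equation for $Q_N$.

Combining a multiplier with a compactness argument at fixed time frequency, as is done for linear waves in \cite{MST}, we then obtain a local energy estimate for the difference of two solutions near $Q_N$. For $N<N_c$ it gives Theorem \ref{thm.main} directly, in the manner of \cite{KMM}. At $N_c$ the branch of ground states ends. There we follow the compactness and rigidity scheme of \cite{MM}, and apply the estimate to a limit solution and its time translate.

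For Theorem \ref{thm.life} we continue the branch beyond $N_c$ by approximate ground states with exponentially small error, an idea familiar from \cite{MR}. This bounds the lifetime from below. A virial estimate with an exponentially growing multiplier bounds it from above.

\subsection{Notation and conventions}
\begin{itemize}
\item $r=|x|$, $\jx=(1+r^2)^{1/2}$, $\la f,g\ra=\int\bar fg$, and $\|\cdot\|$ is the norm of $L^2(\R^3)$.
\item $G\sigma=|x|^{-1}*\sigma$ and $D_ru=r^{-1}\partial_r(ru)$. The angular part of $\nabla$ is $\nabla^\perp$.
\item $f\les g$ means $f\le Cg$, and $f\sim g$ means $f\les g\les f$.
\item Hardy's inequality $\||\cdot-y|^{-1}f\|\le2\|\nabla f\|$ is used freely.
\item $\Omega(u)$ is the set of weak $H^1$ limit points of $u(t)$ as $t\to\infty$. By local compactness and uniqueness, the flow is weakly continuous on bounded subsets of $H^1$. Hence $\Omega(u)$ is invariant under the flow in both time directions.
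\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec.vir} contains the virial estimates and the proof of Theorem \ref{thm.2Z}. Section \ref{sec.spec} treats the linearized operator. Theorems \ref{thm.main} and \ref{thm.life} are proved in Sections \ref{sec.main} and \ref{sec.life}. The Appendix constructs the branch of exact and approximate ground states.

\section{Virial estimates: Arbitrary data}\label{sec.vir}

The results of this section need no closeness to a ground state.

\subsection{The virial inequality}
A \emph{weight} is a nondecreasing function $h\in W^{3,\infty}(0,\infty)$ with $h(0)=0$. Put $\mathbf h=h(r)x/r$ and $\cM_h(w)=2\Im\int h\,\bar w\,\partial_rw$. If $iw_t=-\Delta w+Vw+S$ with $V$ real, then
\begin{equation}\label{virial}
\begin{split}
\frac d{dt}\cM_h(w)={}&4\int\Big(h'|\partial_rw|^2+\frac hr|\nabla^\perp w|^2\Big)-\int(\Delta\dv\mathbf h+2h\,\partial_rV)|w|^2\\
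&+2\Re\int\bar S\,(2h\,\partial_rw+w\dv\mathbf h).
\end{split}
\end{equation}
In our applications this holds for $H^1$ solutions by the usual regularization. We have $\Delta\dv\mathbf h=h'''+4h''/r$ and $\int h'|\partial_ru|^2=\int h'|D_ru|^2+\int h''r^{-1}|u|^2$. For a solution of \eqref{eq}, therefore,
\begin{equation}\label{vir}
\frac d{dt}\cM_h(u)\ge4\int h'|D_ru|^2+\cP_h(u),\qquad\cP_h(u):=-\int\big(h'''+2h\,\partial_r\Phi[u]\big)|u|^2 .
\end{equation}

\begin{lemma}\label{lem.force}
Let $u\in H^1$ and $\rho=|u|^2$.
\begin{enumerate}
\item[(a)] If $h\not\equiv0$ is a weight and $g=h/r^2$ is bounded and nonincreasing, then
\[
\cP_h(u)\ge\frac1{g(0)}\Big(\int g\rho\Big)^2-2Z\int g\rho-\int h'''\rho .
\]
\item[(b)] Given $R_0>0$ and $0<q_1<q_2$, there is $R_1$ such that if $\int_{r\le R_0}\rho\ge Z+q_2$ and the weight $h$ vanishes on $[0,R_1]$, then
\[
\cP_h(u)\ge\int\big(2q_1hr^{-2}-h'''\big)\rho .
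\]
\end{enumerate}
\end{lemma}

\begin{proof}
The nucleus contributes $-2Z\int hr^{-2}\rho$. With $\phi=G\rho$, the repulsion contributes $I=-2\int\rho\,\mathbf h\cdot\nabla\phi$.

(a) Since $-\Delta\phi=4\pi\rho$, integration by parts gives
\[
I=\frac1{4\pi}\int\Big(\frac{2h}r-h'\Big)|\partial_r\phi|^2+h'|\nabla^\perp\phi|^2 .
\]
Both coefficients are nonnegative, because $2h/r-h'=-r^2g'$. The spherical mean of $\partial_r\phi$ is $-m(r)/r^2$, where $m(r)=\int_{|x|\le r}\rho$. Two applications of Cauchy--Schwarz give
\[
I\ge\int_0^\infty(-g')m^2\,dr\ge\frac1{g(0)}\Big(\int_0^\infty(-g')m\,dr\Big)^2=\frac1{g(0)}\Big(\int g\rho\Big)^2 .
\]

(b) By symmetry,
\begin{equation}\label{mono}
I=\iint\frac{(\mathbf h(x)-\mathbf h(y))\cdot(x-y)}{|x-y|^3}\rho(x)\rho(y)\,dx\,dy .
\end{equation}
The kernel is nonnegative, since $\mathbf h$ is the gradient of a convex function. Keeping only the pairs with one point in $\{r\le R_0\}$, we get $I\ge2(Z+q_2)(1-CR_0/R_1)\int hr^{-2}\rho$.
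\end{proof}

\subsection{Moving radii}
Let either $k=2$ and $r_0=0$, or $k=101$ and $r_0>0$. Put
\[
h(s)=\frac{s^k}{1+s^k},\qquad\psi(s)=\int_0^s\sigma h'(\sigma)\,d\sigma\sim\min(s,1)^{k+1}.
\]
With $s=(r-r_0)_+/R$, let $h_R(r)=h(s)$, $\cM_R=\cM_{h_R}$, $\cP_R=\cP_{h_R}$ and $\Psi_R(u)=\int\psi(s)|u|^2$. If $R=R(t)>0$ is affine, then $\partial_th_R=-\dot Rsh_R'$, $\partial_r\psi(s)=sh_R'$ and $\partial_t\psi(s)=-\dot Rs^2h_R'$. So \eqref{vir} and the continuity equation give
\begin{equation}\label{moving}
\frac d{dt}\big(\cM_R(u)-\dot R\,\Psi_R(u)\big)\ge\cP_R(u)+\int h_R'\,|2D_ru-i\dot Rsu|^2\ge\cP_R(u).
\end{equation}

\begin{lemma}\label{lem.nonrad}
Let $u$ be a solution. Suppose that $\cP_R\ge-C_1R^{-k}$ for all $R\ge1$, both on $\{u(t):t\ge0\}$ and on $\Omega(u)$. Then, with $C=C(C_1,k)$ and for all $R,R'\ge1$,
\begin{gather}
\limsup_{t\to\infty}\cM_R(u(t))-\liminf_{t\to\infty}\cM_{R'}(u(t))\le C(1+\|u\|^2)\min(R,R')^{(1-k)/2},\label{osc}\\
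|\cM_R(\varphi)|\le C(1+\|\varphi\|^2)R^{(1-k)/2}\qquad\text{for all }\varphi\in\Omega(u).\label{nonrad}
\end{gather}
\end{lemma}

\begin{proof}
Let $v=\min(R,R')^{(1-k)/2}$. If $t_2-t_1$ is large, we can join $R(t_1)=R$ to $R(t_2)=R'$ by a function with slope $v$ followed by slope $-v$. Then $\int R(t)^{-k}dt\les v$. Integrating \eqref{moving} over the two pieces gives
\[
\cM_{R'}(u(t_2))\ge\cM_R(u(t_1))-C(1+\|u\|^2)v,
\]
which implies \eqref{osc}.

The functional $\cM_R-\cM_{R'}$ is weakly continuous on bounded sets of $H^1$, because $h_R-h_{R'}$ vanishes at infinity. Thus \eqref{osc} bounds $|\cM_R(\varphi)-\cM_{R'}(\varphi)|$. Letting $R'\to\infty$ gives \eqref{nonrad} with $\|u\|$ in place of $\|\varphi\|$. In particular $\cM_R\to0$ uniformly on $\Omega(u)$ as $R\to\infty$. Now apply \eqref{moving} to the solution with datum $\varphi$ and to $R(t)=R+R^{(1-k)/2}|t|$, on $[0,\infty)$ and on $(-\infty,0]$. This gives the upper and the lower bound in \eqref{nonrad}.
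\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.2Z}]
Take $k=2$ and let constants depend on $\|u\|$. By Lemma \ref{lem.force}(a),
\begin{equation}\label{P2}
\cP_R\ge R^{-2}N_R(N_R-2Z)-CR^{-3},\qquad N_R(u):=\int(1-h_R)|u|^2 .
\end{equation}
Hence $\cP_R\ge-CR^{-2}$ for $R\ge1$, and Lemma \ref{lem.nonrad} applies.

It suffices to show that $\|\varphi\|^2\le2Z$ for all $\varphi\in\Omega(u)$. Suppose that this fails for some $\varphi$, and let $u_*$ be the solution with datum $\varphi$. Then $|\cM_R(u_*(t))|\le CR^{-1/2}$ for all $t\in\R$ and $R\ge1$. Let $R(t)=R_0+vt$ with $v=\lambda R_0^{-1/2}$ and $\lambda\ge1$. Integrating \eqref{moving} and dividing by $v$, we find
\[
\Psi_{R(t)}(u_*(t))\le\Psi_{R_0}(\varphi)+C/\lambda,\qquad t\ge0 .
\]
Now $\Psi_{R_0}(\varphi)\to0$ as $R_0\to\infty$, and $\|\varphi\|^2-N_R(u_*)\les\Psi_R(u_*)^{2/3}$ because $h\les\psi^{2/3}$. We may therefore fix $\lambda$ and $c>0$ such that $\cP_{R(t)}(u_*(t))\ge cR(t)^{-2}$ for all $t\ge0$ and all large $R_0$. Integrating \eqref{moving} over $[0,\infty)$ gives
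\[
\cM_{R_0}(\varphi)-v\Psi_{R_0}(\varphi)\le-\frac c{vR_0}.
\]
The same argument for the solution $\overline{u_*(-t)}$ gives this inequality with $-\cM_{R_0}(\varphi)$ in place of $\cM_{R_0}(\varphi)$. Adding the two, we get $\Psi_{R_0}(\varphi)\ge c/\lambda^2$ for all large $R_0$, a contradiction.
\end{proof}

\begin{prop}\label{prop.decay}
Suppose that $\|\nabla u(t)\|\le C_0$ and $\int_{r\le R_0}|u(t)|^2\ge Z+q_2$ for all $t\ge0$, where $q_2>0$. Then $\|\jx^{21}\varphi\|\le C$ for all $\varphi\in\Omega(u)$, with $C$ depending only on $Z,C_0,R_0,q_2$.
\end{prop}

\begin{proof}
The hypotheses pass to $\Omega(u)$. Take $q_1=q_2/2$, $k=101$, and $r_0=R_1$ from Lemma \ref{lem.force}(b). Since $|s^3h'''(s)|\les h(s)$, there is $R_2$ such that, for all $R\ge1$, we have $|h_R'''|\le q_1h_Rr^{-2}$ for $r\ge R_2$ and $|h_R'''|\les R^{-k}$ for $r\le R_2$. The mass in a fixed ball is bounded in terms of $C_0$. Hence
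\[
\cP_R(u)\ge q_1\int h_Rr^{-2}|u|^2-CR^{-k},
\]
and Lemma \ref{lem.nonrad} applies.

Let $u_*$ be the solution with datum $\varphi\in\Omega(u)$. Let $\mu_R(t)=\int\chi(r/R)|u_*(t)|^2$, where $0\le\chi\in C_c^\infty(\frac12,4)$ equals $1$ on $[1,2]$. For large $R$ we have $h_R\sim1$ and $h_R'\sim R^{-1}$ on the support of $\chi(r/R)$. By \eqref{vir} and \eqref{nonrad},
\[
\mu_R(0)\le\int_0^1(\mu_R+|\dot\mu_R|)\,dt\les R^2\Big(\sup_t|\cM_R(u_*(t))|+R^{-k}\Big)\les(1+\|\varphi\|^2)R^{-48}.
\]
Summing over large dyadic $R$ gives $\|\varphi\|^2\le C+\frac12(1+\|\varphi\|^2)$. So $\|\varphi\|\les1$, and the same estimate gives the claim.
\end{proof}

\section{The linearized operator: Absence of eigenvalues}\label{sec.spec}

From now on we fix $N\in(Z,N_c]$ and write
\begin{gather*}
Q=Q_N,\qquad\omega=\omega_N,\qquad q=N-Z>0,\qquad\Phi=\Phi[Q],\\
U=\Phi+\omega,\qquad L=-\Delta+U,\qquad Kf=Q\,G(Qf).
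\end{gather*}
Then $L\ge0$ with kernel $\mathbb CQ$, and $\la f,Kf\ra>0$ for $f\ne0$. The linearization of \eqref{eq} at $e^{i\omega t}Q$ is $iw_t=Lw+2K\Re w$. We prove the following statement through a series of lemmas.

\begin{prop}\label{prop.spec}
Let $\lambda\in\R\setminus\{0\}$. If $f,g\in H^2(\R^3)$ satisfy
\begin{equation}\label{eig}
(L+2K)f=\lambda g,\qquad Lg=\lambda f,
\end{equation}
then $f=g=0$.
\end{prop}

\subsection{Bounds on the ground state}
Define the functions of $r$
\[
a=\sqrt{4\pi}\,rQ,\quad W=4\pi Q^2,\quad n=Z-\int_0^ra^2,\quad\alpha=-\frac{a'}a,\quad\beta=-\frac{Q'}Q=\alpha+\frac1r .
\]
By Newton's theorem,
\begin{equation}\label{ode}
a''=Ua,\qquad U'=\frac n{r^2},\qquad(rU)''=-\frac{a^2}r,\qquad(rU)'=\omega+\int_r^\infty\frac{a^2}s\,ds>0 .
\end{equation}
Moreover $r\Phi\to-Z$ at $0$ and $r\Phi\to q$ at infinity. So $U$ changes sign exactly once, from negative to positive. By comparison, $a$ and $a'$ are $O(e^{-c\sqrt r})$ at infinity.

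\begin{lemma}\label{lem.shape}
We have $\beta>0$ and $\beta'=\alpha^2-U-r^{-2}\le0$. Wherever $U>0$, we have $\alpha>0$ and $U\le\alpha^2+\alpha/(2r)$.
\end{lemma}

\begin{proof}
The function $r^2Q'$ vanishes at $0$ and at infinity, and its derivative $r^2UQ$ is first negative and then positive. Hence $Q'<0$.

The function $y=a^2\beta'=a'^2-Ua^2-a^2/r^2$ also vanishes at both ends. By \eqref{ode}, $y'=W(2\beta-n)$, so $(y'/W)'=2y/a^2+a^2$. Thus $y$ has no positive maximum, and $y\le0$.

On the half-line where $U>0$, the function $a$ is convex and decays, so $\alpha>0$. There $z=ra'^2-\frac12aa'-rUa^2$ satisfies
\[
z'=\tfrac12(a'^2-Ua^2)-(rU)'a^2\le\frac z{2r}.
\]
So $z/\sqrt r$ decreases to $0$. Hence $z\ge0$, which is the last claim.
\end{proof}

\begin{lemma}\label{lem.AB}
The functions $A=r^3U'$ and $B=r^4W$ satisfy $\sup A<4$ and $\sup B<27/2$.
\end{lemma}

\begin{proof}
Let $\xi=r\beta$ and $\Theta=r^2U$. By Lemma \ref{lem.shape}, $\Theta\ge-1$ everywhere, $\Theta\le0$ where $\xi\le1$, and $\Theta\le3/2$ where $\xi\le2$. By \eqref{ode},
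\[
A+\Theta=r^2(rU)'>0,\qquad rA'=A-B,\qquad rB'=(4-2\xi)B .
\]
Since $\beta$ is nonincreasing, $W(\tau r)\ge W(r)e^{2\xi(r)(1-\tau)}$ for $\tau\le1$. Write Taylor's formula for $sU(s)$ at $s=r$, evaluate it at $s=r/3$, and multiply by $r$. This gives
\[
-3\le3\Theta(r/3)\le\Theta-\tfrac23(A+\Theta)-J(\xi)B,\qquad J(\xi):=\int_{1/3}^1\big(\tau-\tfrac13\big)\tau e^{2\xi(1-\tau)}d\tau ,
\]
where the right side is evaluated at $r$. The measure $(\tau-\frac13)\tau\,d\tau$ has mass $14/81$, and the mean of $1-\tau$ with respect to it is $4/21$. By Jensen's inequality,
\begin{equation}\label{AB}
\tfrac23A+\tfrac{14}{81}e^{8\xi/21}B\le3+\tfrac13\Theta .
\end{equation}

Both $A$ and $B$ attain positive maxima. At the maximum of $A$ we have $A=B$ and $B'=-rA''\ge0$, so $\xi\le2$. If $\xi\le1$, then \eqref{AB} gives $A\le243/68<4$. If $1\le\xi\le2$, then $e^{8\xi/21}\ge29/21$ and $A\le\frac72\cdot\frac{243}{220}<4$.

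At the maximum of $B$ we have $\xi=2$. Using $A>-\Theta$ and $e^{16/21}>2$, we get $\frac{28}{81}B\le3+\Theta\le\frac92$. Hence $B\le729/56<27/2$.
\end{proof}

\begin{lemma}\label{lem.gap}
On radial functions orthogonal to $Q$ we have $L\ge\omega$.
\end{lemma}

\begin{proof}
We first show that $\Phi/Q$ is nondecreasing. The function
\[
\chi=-r\Phi=-q+\int_r^\infty(s-r)\frac{a^2}s\,ds
\]
is decreasing, and we claim that $\chi''\ge U\chi$. This is clear unless $\chi(r)>0$ and $U(r)>0$. In that case $U(s)\ge U(r)$ for $s\ge r$, so $a(s)\le a(r)e^{-\sqrt{U(r)}(s-r)}$, and therefore $\chi(r)\le\chi''(r)/(4U(r))$. This proves the claim. Consequently $\chi'a-\chi a'$ increases to $0$, and $\chi/a$ is nonincreasing.

If the lemma fails, then $-\Delta+\Phi$ has a second radial eigenfunction $\psi\perp Q$ with eigenvalue $E<0$. It decays exponentially and has exactly one node, and we take it positive near $0$. Since $1/Q$ is strictly increasing, $\Phi/Q$ is nondecreasing and $\int\psi Q=0$, we have $\int\psi<0$ and $\int\Phi\psi\le0$. But integrating the eigenvalue equation over $\R^3$ gives $\int\Phi\psi=E\int\psi>0$.
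\end{proof}

In \eqref{eig} we may assume that $f,g$ are real and $\lambda>0$. We may also treat separately their radial parts and their parts with zero spherical means. With $\phi=2G(Qf)$ and $f_\pm=f\pm g$, the system becomes
\begin{equation}\label{pm}
(L\mp\lambda)f_\pm=-Q\phi,\qquad-\Delta\phi=4\pi Q(f_++f_-).
\end{equation}

\subsection{Higher angular momenta: $\ell\ge1$}
\begin{lemma}
Proposition \ref{prop.spec} holds if $f$ and $g$ have zero spherical means.
\end{lemma}

\begin{proof}
Since $\la Q\phi,f_-\ra=-\la f_-,(L+\lambda)f_-\ra\le0$, we have $\|\nabla\phi\|^2\le4\pi\la Q\phi,f_+\ra$. Multiply the equation for $f_+$ by $(r\partial_r+\frac32)f_+$, with a cutoff at infinity that is then removed. This gives
\[
\|\nabla f_+\|^2-\frac12\int\frac A{r^2}f_+^2+\la rQ\phi,\partial_rf_+\ra+\frac32\la Q\phi,f_+\ra=0 .
\]
Now $\|\nabla^\perp f_+\|^2\ge2\|f_+/r\|^2$ and $A<4$, so the first two terms add up to at least $\|\partial_rf_+\|^2$. Completing the square, we get $\la Q\phi,f_+\ra\le\frac16\|rQ\phi\|^2$. For functions with zero spherical means, Hardy's inequality reads $\|\phi/r\|^2\le\frac49\|\nabla\phi\|^2$. Therefore
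\[
\|\nabla\phi\|^2\le\frac16\int\frac B{r^2}\phi^2\le\frac2{27}(\sup B)\|\nabla\phi\|^2 .
\]
By Lemma \ref{lem.AB}, $\phi=0$. Hence $f=0$ and $g=0$.
\end{proof}

\subsection{The radial sector: $\ell=0$}
\begin{lemma}
Proposition \ref{prop.spec} holds if $f$ and $g$ are radial.
\end{lemma}

\begin{proof}
The equation $Lg=\lambda f$ gives $f\perp Q$. If $\lambda\le\omega$, Lemma \ref{lem.gap} gives
\[
\la f,(L+2K)f\ra=\lambda^2\la f,L^{-1}f\ra\le\omega\|f\|^2\le\la f,Lf\ra,
\]
so $f=0$. Let now $\lambda>\omega$, and suppose that $f\neq0$. Put
\[
y=2\int_{|x|\le r}Qf\,dx,\qquad z=2a^2(f/Q)' .
\]
Then $\phi'=-y/r^2$. Since $Q^{-1}L(Q\varphi)=-a^{-2}(a^2\varphi')'$ for radial $\varphi$, the system \eqref{eig} gives
\begin{equation}\label{yz}
a^{-2}y'=2f/Q,\qquad\lambda y=-2a^2(g/Q)',\qquad a^{-2}z'=2(\phi-\lambda g/Q),
\end{equation}
and hence
\begin{equation}\label{beam}
(a^{-2}y')'=a^{-2}z,\qquad(a^{-2}z')'=a^{-2}(\lambda^2-2W)y .
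\end{equation}
As $r\to0$, the functions $y,z$ tend to $0$, while $a^{-2}y'$ and $a^{-2}z'$ stay bounded.

We claim that there are arbitrarily large $r_*$ at which, after multiplying $(f,g)$ by a real constant,
\begin{equation}\label{cone}
y>0,\qquad z>0,\qquad y'<0,\qquad z'<0 .
\end{equation}
The functions $v_\pm=\sqrt{4\pi}\,rf_\pm\in H^2(0,\infty)$ satisfy $v_\pm''=(U\mp\lambda)v_\pm+a\phi$. Since $U\to\omega<\lambda$ and $U'\in L^1(1,\infty)$, Gronwall's inequality for $v_+'^2+(\lambda-U)v_+^2$ gives
\[
|v_+(r)|+|v_+'(r)|\les\int_r^\infty a|\phi|\qquad\text{for large }r .
\]
Since $y(\infty)=0$, we also have $|\phi(r)|\les\sup_{[r,\infty)}(|v_+|+|v_-|)$. It follows that
\[
\sup_{[r,\infty)}\big(|v_+|+|v_+'|+a|\phi|\big)\le o(1)\sup_{[r,\infty)}|v_-|\qquad\text{as }r\to\infty .
\]
If $v_-$ vanished near infinity, so would $y$, and then $y\equiv0$ by \eqref{beam}. Hence there are arbitrarily large $r_*$ with $|v_-(r_*)|=\sup_{[r_*,\infty)}|v_-|>0$. Normalize so that $v_-(r_*)=-1$, and let $k_0=\sqrt{\omega+\lambda}$. On $[r_*,\infty)$ we have $v_-''=k_0^2v_-+o(1)$. Integrating against $e^{-k_0(r-r_*)}$ gives $v_-'(r_*)=k_0+o(1)$. By \eqref{yz}, at $r_*$,
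\[
\frac{\lambda y}a=k_0-\alpha+o(1),\quad\frac za=k_0-\alpha+o(1),\quad\frac{y'}a=-1+o(1),\quad\frac{z'}a=-\lambda+o(1).
\]
Lemma \ref{lem.shape} gives $\alpha^2\le U+r^{-2}\to\omega<k_0^2$, and the claim follows.

Since $W$ decreases strictly to $0$, there is $r_0\ge0$ such that $\lambda^2-2W$ is negative on $(0,r_0)$ and positive on $(r_0,\infty)$. Take $r_*>r_0$. By \eqref{beam}, the signs \eqref{cone} persist as $r$ decreases from $r_*$ to $r_0$. If $r_0=0$, this contradicts $y(0)=0$. If $r_0>0$, consider $I=a^{-2}(y'z-yz')$. It vanishes at $0$, and
\[
I'=a^{-2}\big(z^2+(2W-\lambda^2)y^2\big)\ge0\qquad\text{on }(0,r_0].
\]
So $(z/y)'=-a^2I/y^2\le0$ wherever $y\ne0$ in $(0,r_0]$. Let $(r_1,r_0]$ be the largest interval on which $y>0$. On it $z/y\ge(z/y)(r_0)>0$. Hence $a^{-2}y'$ is increasing there, and so it is negative. Therefore $y(r_1)\ge y(r_0)>0$. This forces $r_1=0$ and again contradicts $y(0)=0$.
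\end{proof}

The last two lemmas prove Proposition \ref{prop.spec}.

\section{Proof of Theorem \ref{thm.main}}\label{sec.main}

We use the norms
\begin{gather*}
\|w\|_X^2=\|\nabla w\|^2+\int(\omega+\jx^{-1})|w|^2,\qquad\|w\|_*=\|\jx^{-1}w\|,\\
\|w\|_Y^2=\|w\|_*^2+\|\jx^{-3/2}\nabla w\|^2,
\end{gather*}
and, for $R\ge1$, the quadratic form
\[
\cB_R(w)=\int\jx^2\la x/R\ra^{-5}|\nabla w|^2+\jx\la x/R\ra^{-3}|w|^2\ \ge\ \cB_1(w)=\|w\|_Y^2 .
\]
Let $P$ be the orthogonal projection onto $Q^\perp$.

\subsection{A local energy estimate}
The linearized equation for $(\Re w,\Im w)$ is generated by $\cL(\zeta_1,\zeta_2)=(L\zeta_2,-(L+2K)\zeta_1)$. Put $\|F\|_-=\|\jx^{-2}F\|_{H^{-1}}$, so that $\|\cL\zeta\|_-\les\|\zeta\|_Y$.

\begin{lemma}\label{lem.freq}
For every $\mu>0$ there is $R\ge1$ such that, for all $\tau\in\R$ and $\zeta\in H^1(\R^3;\mathbb C^2)$,
\[
\|\zeta\|_*^2\le\mu\,\cB_R(\zeta)+R\la\tau\ra^{-2}\|P(i\tau-\cL)\zeta\|_-^2+R\,|\la Q,\zeta\ra|^2 .
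\]
\end{lemma}

\begin{proof}
Otherwise, for each integer $R=j$ there is a counterexample $(\tau_j,\zeta^j)$ with $\|\zeta^j\|_*=1$. Since $\cB_j(\zeta^j)\le1/\mu$, a subsequence converges to some $\zeta\in H^1$, weakly for $\|\cdot\|_Y$ and strongly for $\|\cdot\|_*$. Thus $\zeta\ne0$ and $\la Q,\zeta\ra=0$. If $|\tau_j|\to\infty$, then $P\zeta=0$, which is impossible. So we may assume that $\tau_j\to\tau$. Then $\zeta\in H^2$ and, for some $c\in\mathbb C$,
\[
i\tau\zeta_1=L\zeta_2,\qquad i\tau\zeta_2=-(L+2K)\zeta_1+cQ .
\]
If $\tau=0$, pairing the second equation with $\zeta_1$ gives $\zeta_1=0$. If $\tau\ne0$, Proposition \ref{prop.spec} with $f=\zeta_1$ and $g=-i\zeta_2+cQ/\tau$ gives $\zeta_1=0$. In both cases $L\zeta_2=0$, so $\zeta=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop.local}
There are $\eta>0$ and a weight $h$ with the following property. Let $u,p\in C([t_1,t_2];H^1)$ satisfy
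\[
iu_t=(H[u]-\nu_1)u,\qquad ip_t=(H[p]-\nu_2)p+S,
\]
where $\nu_1,\nu_2$ are real continuous functions of $t$. Suppose that $w=u-p$ satisfies $\Im\la Q,w\ra=0$ and
\[
\|w\|_X+\|p-Q\|_X+\|\jx^{20}(p-Q)\|+|\nu_2+\omega|\le\eta\qquad\text{on }[t_1,t_2].
\]
Then
\begin{equation}\label{local}
\begin{split}
\int_{t_1}^{t_2}\|w\|_Y^2\,dt\les{}&|\cM_h(w(t_2))-\cM_h(w(t_1))|+\|w(t_1)\|_*^2+\|w(t_2)\|_*^2\\
&+\int_{t_1}^{t_2}\big(\|\jx^5S\|^2+|\la Q,w\ra|^2\big)\,dt .
\end{split}
\end{equation}
Moreover, the function $\Gamma=\Phi[u]-\nu_1-\Phi[p]+\nu_2$ satisfies
\begin{equation}\label{Gamma}
|\Gamma|\les\jx\big(\|w\|_*+\eta\|w\|_Y+|\Re\la Q,S\ra|\big).
\end{equation}
\end{prop}

\begin{proof}
Implicit constants below do not depend on the small number $\eta$, which is fixed last.

\emph{Step 1: The equation for $w$.} Write $\Gamma=\phi_0+\phi_1+b(t)$, where
\[
\phi_0=2G(Q\Re w),\qquad\phi_1=2G\big(\Re\,\overline{(p-Q)}\,w\big)+\int\Big(\frac1{|x-y|}-\frac1{\la y\ra}\Big)|w(y)|^2dy .
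\]
The last kernel is bounded by $2\jx|x-y|^{-1}\la y\ra^{-1}$. Hardy's inequality gives $|\phi_0|\les\|w\|_*$ and $|\phi_1|\les\eta\jx\|w\|_Y$. It also gives $H[p]-\nu_2=L+V_1$ with $|V_1|\les\eta$. We have
\begin{equation}\label{weq}
iw_t=(L+V_1)w+\Gamma u-S=(H[u]-\nu_1)w+\Gamma p-S .
\end{equation}
Apply $\Re\la Q,\cdot\ra$ to the first form. The left side vanishes and $\Re\la Q,u\ra\ge N/2$. So $|b|\les\|w\|_*+\eta\|w\|_Y+|\Re\la Q,S\ra|$, which proves \eqref{Gamma}. It follows that
\begin{equation}\label{wlin}
iw_t=Lw+2K\Re w+bQ+F,\qquad\|\jx^{-2}F\|\les\eta\|w\|_Y+\|S\| ,
\end{equation}
where $F=V_1w+\phi_1u+(\phi_0+b)(u-Q)-S$.

\emph{Step 2: The virial estimate.} For $R\ge1$ let $h=r\la r\ra^2\la r/R\ra^{-3}$. Uniformly in $R$,
\[
\min(h',h/r)\ge\la r\ra^2\la r/R\ra^{-5},\qquad|\Delta\dv\mathbf h|\les\la r/R\ra^{-3}.
\]
We apply \eqref{virial} to the second form of \eqref{weq}. Here
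\[
\Phi[u]=\Phi+G|w|^2+G\sigma,\qquad\sigma=|p|^2-Q^2+2\Re\bar pw .
\]
The contribution of $G|w|^2$ is nonnegative by \eqref{mono}. Outside a fixed ball, $-2h\Phi'\ge qhr^{-2}$, and this dominates $\Delta\dv\mathbf h$. Inside the ball, these two terms contribute $O(\|w\|_*\|w\|_Y)$.

By interpolation $\|\jx^{10}p\|_{L^3}\les1$, so $\|\jx^{10}\sigma\|\les\eta$ by Sobolev's inequality. Splitting the integral for $\nabla G\sigma$ at $|x-y|=\jx/2$, we get $|\nabla G\sigma|\le C\eta\jx^{-2}+E$ with $\|\jx^6E\|\les\eta$. Hence
\[
\int h|\nabla G\sigma||w|^2\les\eta\,\cB_R(w)+\eta\|\jx^{-3/2}w\|_{L^4}^2\les\eta\,\cB_R(w).
\]
The source contributes at most $C\|\jx^5(\Gamma p-S)\|\|w\|_Y$, which we estimate by \eqref{Gamma}. For small $\eta$ we obtain
\begin{equation}\label{BR}
\cB_R(w)\le C_2\frac d{dt}\cM_h(w)+C_3\big(\|w\|_*^2+\|\jx^5S\|^2\big),
\end{equation}
with $C_2,C_3$ independent of $R$.

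\emph{Step 3: Conclusion.} Choose $R$ by Lemma \ref{lem.freq} with $\mu=1/(2C_3)$. Apply that lemma to
\[
\zeta(\tau)=\int_{t_1}^{t_2}e^{-i\tau t}(\Re w,\Im w)\,dt .
\]
By \eqref{wlin}, $P(i\tau-\cL)\zeta$ is the Fourier transform of $P(\Im F,-\Re F)\mathbf 1_{[t_1,t_2]}$ plus two boundary terms of size $\|w(t_j)\|_*$. Integrate in $\tau$ and use Plancherel's theorem. We get
\[
\int\|w\|_*^2\le\frac1{2C_3}\int\cB_R(w)+C_R\Big(\sum_{j=1,2}\|w(t_j)\|_*^2+\int\eta^2\|w\|_Y^2+\|S\|^2+|\la Q,w\ra|^2\Big).
\]
Insert this into the time integral of \eqref{BR}. For $\eta$ small enough we obtain \eqref{local}.
\end{proof}

\subsection{Modulation}
Fix $\delta\in(0,\frac14)$ and a smooth $\theta:\R\to[0,1]$ that equals $1$ on $(-\infty,(1-2\delta)q]$ and $0$ on $[(1-\delta)q,\infty)$. Put
\[
\Lambda_\nu(x)=\nu\,\theta(\nu|x|),\qquad\text{so that }\Lambda_\nu=\nu\text{ for }\nu\le0 .
\]
Constants may depend on $\delta$, whose value matters only in Section \ref{sec.life}. The next lemma is proved in the Appendix.

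\begin{lemma}\label{lem.branch}
We have $\la f,Lf\ra\gtrsim\|f\|_X^2$ for $f\perp Q$. For $\nu$ near $-\omega$ there are positive radial functions $p_\nu$ with $p_{-\omega}=Q$ and $H[p_\nu]p_\nu=\Lambda_\nu p_\nu$, such that:
\begin{enumerate}
\item[(a)] The map $\nu\mapsto\jx^{21}p_\nu$ is $C^1$ for $\|\cdot\|_X$, and $\kappa:=\partial_\nu\|p_\nu\|^2\big|_{\nu=-\omega}>0$.
\item[(b)] If $\nu\le0$, then $p_\nu=Q_{N'}$ and $\nu=-\omega_{N'}$, where $N'=\|p_\nu\|^2$.
\item[(c)] If $H[p]p=\nu p$ with $\nu\le0$ and $\la Q,p\ra>0$, and if $|\nu+\omega|+\|p-Q\|_X+\|\jx(p-Q)\|$ is small, then $p=p_\nu$.
\end{enumerate}
\end{lemma}

The error of $p_\nu$ as a stationary state is $e_\nu=(\nu-\Lambda_\nu)p_\nu$. We set $\mathfrak e(\nu)=\|\jx^5e_\nu\|$, which vanishes for $\nu\le0$.

Let $u$ be as in Theorem \ref{thm.main}. Write $\tu=e^{i\gamma(t)}u=cQ+f$ with $c\ge0$ and $f\perp Q$. By \eqref{F}, $\|f\|_X\les\eps$. For a fixed nonzero $0\le\chi\in C_c^\infty$ we also have
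\[
\Big|\int\chi(|u|^2-Q^2)\Big|\les\|\nabla\chi\|\,D(|u|^2-Q^2)^{1/2}\les\eps,
\]
and so $|c-1|\les\eps$. Thus $\gamma$ can be chosen $C^1$, and
\begin{equation}\label{orb}
\|\tu(t)-Q\|_X\les\eps\qquad\text{for all }t .
\end{equation}
Since $\kappa>0$, the implicit function theorem gives a $C^1$ function $\nu(t)$ such that
\begin{equation}\label{mod}
\tu=p_\nu+w,\qquad\Re\la p_\nu,w\ra=0,\qquad|\nu+\omega|+\|w\|_X\les\eps .
\end{equation}

\begin{lemma}\label{lem.mod}
For all $t_1<t_2$,
\begin{align*}
\int_{t_1}^{t_2}\big(\|w\|_Y^2+|\dot\nu|\big)dt\les{}&|\cM_h(w(t_2))-\cM_h(w(t_1))|\\
&+\|w(t_1)\|_*^2+\|w(t_2)\|_*^2+\int_{t_1}^{t_2}\mathfrak e(\nu)^2dt .
\end{align*}
\end{lemma}

\begin{proof}
We use Proposition \ref{prop.local} for $\tu$ and $p=p_{\nu(t)}$, with $\nu_1=\dot\gamma$, $\nu_2=\nu$ and $S=i\dot\nu\,\partial_\nu p_\nu+e_\nu$. Differentiating the orthogonality condition gives
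\[
\dot\nu\,\big(\la p_\nu,\partial_\nu p_\nu\ra-\Re\la\partial_\nu p_\nu,w\ra\big)=\Re\la p_\nu,\tu_t\ra=\Im\la\Gamma p_\nu-e_\nu,w\ra .
\]
The factor multiplying $\dot\nu$ is close to $\kappa/2$, and $\Re\la Q,S\ra=\la Q,e_\nu\ra$. By \eqref{Gamma}, $|\dot\nu|\les\|w\|_*(\|w\|_Y+\mathfrak e(\nu))$. Hence $\|\jx^5S\|\les\eps\|w\|_Y+\mathfrak e(\nu)$. Also $|\la Q,w\ra|=|\Re\la Q-p_\nu,w\ra|\les\eps\|w\|_*$. For small $\eps$, the lemma follows from \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} for $N<N_c$]
Here $\omega>0$, so $\nu(t)<0$ and $\mathfrak e(\nu(t))=0$ for all $t$. By Lemma \ref{lem.mod}, $\|w\|_Y^2$ and $\dot\nu$ are integrable on $[0,\infty)$. Thus $\nu(t)$ has a limit $\nu_+$. Since $w$ is bounded in $H^1$ and $w_t$ is bounded in $H^{-1}$, the function $\|w\|_*$ is uniformly continuous, so it tends to $0$. Hence $\tu(t)\rightharpoonup p_{\nu_+}$, and Lemma \ref{lem.branch} gives the theorem with $N_+=\|p_{\nu_+}\|^2$.
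\end{proof}

\subsection{The maximal ion: $N=N_c$}
Now $\omega=0$, and $\nu(t)$ may be positive.

\begin{lemma}\label{lem.rigid}
If $\eps$ is small, every element of $\Omega(u)$ equals $p_\nu$, up to a phase, for some small $\nu\le0$.
\end{lemma}

\begin{proof}
Let $u_*$ be a solution with values in $\Omega(u)$. By \eqref{F} and weak lower semicontinuity, $\cF_N(u_*)\le\eps^2$. Define $\tu_*=e^{i\gamma_*}u_*$ as above, so that it obeys \eqref{orb}. By \eqref{orb} for $u$, Proposition \ref{prop.decay} applies with constants independent of $u$ and $\eps$. By interpolation,
\[
\sup_t\|\jx^{20}(\tu_*(t)-Q)\|\to0\qquad\text{as }\eps\to0,
\]
uniformly in $u$. The identity $\Re\la Q,(H[\tu_*]-\dot\gamma_*)\tu_*\ra=0$ then shows that $\sup_t|\dot\gamma_*|\to0$ as well.

Fix $T\in\R$. Apply Proposition \ref{prop.local} to $\tu_*$ and $p=\tu_*(\cdot+T)$, with $S=0$ and difference $d=\tu_*-p$. By conservation of mass,
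\[
\la Q,d\ra=\Re\la Q-\tfrac12(\tu_*+p),d\ra=o(1)\|d\|_*,
\]
so this term can be absorbed. Since $d$ is bounded in $H^1$, we get
\[
\int_{t_1}^{t_2}\|d\|_Y^2\,dt\les\|d(t_1)\|+\|d(t_2)\| .
\]
In particular $\|d\|_*\in L^2(\R)$. So $\|d\|_*\to0$ along some sequences $t_1\to-\infty$ and $t_2\to\infty$. Along them $\|d\|^2\le\|d\|_*\|\jx d\|\to0$, and therefore $d\equiv0$.

Since $T$ was arbitrary, $\tu_*=p$ does not depend on time, and $H[p]p=\nu p$ with $\nu=\dot\gamma_*$ small. The potential $\Phi[p]$ is bounded away from the origin and equals $(\|p\|^2-Z)/r+o(1/r)$ at infinity. For such a potential, $-\Delta+\Phi[p]$ has no positive eigenvalue, by the Kato--Agmon--Simon theorem \cite[Theorem XIII.58]{RS}. So $\nu\le0$, and Lemma \ref{lem.branch}(c) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} for $N=N_c$]
By Lemma \ref{lem.rigid} and the uniqueness of the decomposition \eqref{mod}, we have $\limsup\nu(t)\le0$ and $w(t)\rightharpoonup0$ in $H^1$. In particular $\|w(t)\|_*\to0$. It remains to show that $\nu(t)$ converges.

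Let $h_R$ be the weight of Section \ref{sec.vir} with $k=2$. The function $h-h(\infty)h_R$ vanishes at infinity, and $p_\nu$ is real. Hence
\[
\cM_h(w(t))-h(\infty)\cM_R(u(t))\to0\qquad\text{as }t\to\infty,\text{ for each }R\ge1 .
\]
By \eqref{P2}, the bound \eqref{osc} is available. Taking $R=R'\to\infty$ in it shows that $\cM_h(w(t))$ converges. By Lemma \ref{lem.mod}, the variation of $\nu$ over any interval $[t_1,t_2]$ on which $\nu\le0$ therefore tends to $0$ as $t_1\to\infty$, uniformly in $t_2$.

Suppose that $\nu_-:=\liminf\nu(t)<0$. Starting from a late time at which $\nu$ is close to $\nu_-$, we see that $\nu$ stays negative and converges to $\nu_-$. If instead $\nu_-=0$, then $\nu(t)\to0$. In both cases we conclude as before.
\end{proof}

\section{Proof of Theorem \ref{thm.life}}\label{sec.life}

Let $N=N_c$. By Lemma \ref{lem.branch}, the constant $\kappa$ defined there is the limit in the theorem. Write $u=u_\eps$, $T=T_\eps\in(0,\infty]$ and $E_0=\vartheta/\kappa$. Since $\cF_N(u)\les\eps^2$, the decomposition \eqref{mod} holds for all times.

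Conservation of mass gives $\|w\|^2=N_c+\eps-\|p_\nu\|^2\les\eps$. Hence $|\cM_h(w)|\les\eps^{3/2}$, and Lemma \ref{lem.mod} becomes
\begin{equation}\label{slow}
\int_{t_1}^{t_2}\big(\|w\|_Y^2+|\dot\nu|\big)dt\les\eps^{3/2}+\int_{t_1}^{t_2}\mathfrak e(\nu)^2dt .
\end{equation}
We also have $\|w(0)\|\les\eps$ and $\int_{r\le\eps^{-1/2}}|w|^2\les\eps^{-1/2}\|w\|_X^2\les\eps^{3/2}$. Therefore, uniformly in $t$,
\begin{equation}\label{charge}
\kappa\nu(0)=\eps+o(\eps),\qquad\kappa\nu(t)\le\eps+o(\eps),\qquad\int_{r\le\eps^{-1/2}}|u(t)|^2=N_c+\kappa\nu(t)+o(\eps).
\end{equation}

\subsection{Barrier penetration}
We need only the leading order of the WKB approximation.

\begin{lemma}\label{lem.wkb}
Let $a_\eps$ be a positive bounded solution of $a''=V_\eps a$ on $[R_1,\infty)$, where $0\le V_\eps\le C/r$. Suppose that $\eps^{-1}V_\eps(s/\eps)$ converges locally uniformly on $(0,\infty)$ to a continuous function $V_0(s)$. Then, locally uniformly in $s>0$,
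\[
\sqrt\eps\,\log\frac{a_\eps(R_1)}{a_\eps(s/\eps)}\to\int_0^s\sqrt{V_0}.
\]
\end{lemma}

\begin{proof}
The function $\alpha=-a_\eps'/a_\eps$ is nonnegative by convexity and solves $\alpha'=\alpha^2-V_\eps$. It satisfies $\alpha\le\sqrt{C/r}$, since otherwise it would blow up at a finite radius. So $y(s)=\eps^{-1/2}\alpha(s/\eps)$ satisfies
\[
0\le y\le\sqrt{C/s},\qquad\sqrt\eps\,y'=y^2-V_0+o(1).
\]
If $|y^2-V_0|\ge c>0$ at a point, then to the right of it $y$ moves away from $\sqrt{V_0}$ with speed $\gtrsim\eps^{-1/2}$. For small $\eps$ this violates the bounds on $y$. Hence $y\to\sqrt{V_0}$, and we conclude by dominated convergence.
\end{proof}

For small $\nu>0$, the function $a_\nu=\sqrt{4\pi}\,rp_\nu$ solves $a_\nu''=Va_\nu$ with $V=\Phi[p_\nu]-\Lambda_\nu$. Outside a fixed ball $V\sim1/r$, and $a_\nu\sim1$ at any fixed radius. If $\nu/\eps\to E>0$, the lemma applies with
\[
V_0(s)=q/s-E\,\theta(Es).
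\]
Now $e_\nu$ is supported in $r\ge r_\nu:=(1-2\delta)q/\nu$. There $a_\nu(r)\le a_\nu(r_\nu)(r_\nu/r)^6$ by comparison, so $\mathfrak e(\nu)^2\les r_\nu^{11}a_\nu(r_\nu)^2$. Since $\int_0^q\sqrt{q/s-1}\,ds=\pi q/2$, the lemma with $\eps=\nu$ gives
\begin{equation}\label{err}
\mathfrak e(\nu)^2\le\exp\big(-(\pi-5\delta)q/\sqrt\nu\big)\qquad\text{for small }\nu>0 .
\end{equation}

\subsection{Lower bound on the lifetime}
We may assume that $T<\infty$. Fix $E_1\in(E_0,1/\kappa)$. By \eqref{charge}, $\nu(T)=\eps E_0+o(\eps)$, and there is a last time $t_1<T$ at which $\nu=\eps E_1$. On $[t_1,T]$ we have $\nu\le\eps E_1$. So \eqref{slow} and \eqref{err} give
\[
(E_1-E_0)\eps+o(\eps)\les\eps^{3/2}+T\exp\big(-(\pi-5\delta)q/\sqrt{\eps E_1}\big).
\]
Let $\eps\to0$, and then $E_1\downarrow E_0$ and $\delta\downarrow0$. We obtain $\liminf\sqrt\eps\log T\ge\pi q/\sqrt{E_0}$.

\subsection{Upper bound on the lifetime}
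Fix $\delta$ and $E_1\in(0,E_0)$. It suffices to show that $T<T_1:=\exp(\pi q/\sqrt{\eps E_1})$ for small $\eps$. Suppose that $T\ge T_1$ along a sequence $\eps\to0$. We derive two incompatible bounds on the time average of the mass in a shell.

By \eqref{charge}, $E_0-o(1)\le\nu/\eps\le1/\kappa+o(1)$ on $[0,T_1]$. By \eqref{slow} and \eqref{err}, there is $c_0>0$ such that
\[
\frac1{T_1}\int_0^{T_1}\|w\|_*^2\,dt\le e^{-c_0/\sqrt\eps}.
\]
Let $I(q,E)=\int_0^{s_1}\sqrt{q/s-E}\,ds$. We fix $s_1\in(0,\kappa q/2)$ so small that $2I(q,0)<c_0$. Put
\[
\mu=\frac1{T_1}\int_0^{T_1}\int_{s_1/\eps\le r\le s_1/\eps+1}|u|^2\,dx\,dt .
\]
Since $|u|^2\ge\frac12p_\nu^2-|w|^2$, Lemma \ref{lem.wkb} for $a_\nu$ gives
\begin{equation}\label{mulow}
\liminf\sqrt\eps\log\mu\ge-2I(q,E_0).
\end{equation}

For the other bound, choose $q_0<q_1<q$ so close to $q$ that $I(q_0,E_1)$ is defined and exceeds $I(q,E_0)$. By \eqref{orb}, Lemma \ref{lem.force}(b) applies to $u(t)$ for small $\eps$, with this $q_1$ and a fixed $R_1$. Let $V=(q_0/r-\eps E_1)_+$. Let $a$ now denote the solution of $a''=Va$ that equals $1$ for large $r$. It is nonincreasing. We use the weight $h=\chi a^{-2}\le1$, where $\chi$ is smooth and nondecreasing, vanishes on $[0,R_1]$, and equals $1$ on $[2R_1,\infty)$.

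For $v=a\zeta\in H^1_0(0,\infty)$, integration by parts gives
\begin{gather*}
\int_0^\infty4h'|v'|^2-(h'''+2hV')|v|^2\,dr=\int_0^\infty4h'a^2|\zeta'|^2+\mathcal R|\zeta|^2\,dr,\\
\mathcal R=-4a(h'a')'-(h'''+2hV')a^2 .
\end{gather*}
Let $\alpha=-a'/a$, so that $V=\alpha^2-\alpha'$. Where $\chi=1$,
\[
\mathcal R=(16\alpha\alpha'+8\alpha^3)-(2\alpha''+12\alpha\alpha'+8\alpha^3)-(4\alpha\alpha'-2\alpha'')=0 .
\]
So $\mathcal R$ is supported in $[R_1,2R_1]$. There it is bounded uniformly in $\eps$, and $a\sim a(R_1)$. Apply the identity to $v=ru$ on each ray, and use $-V'\le q_0/r^2$. By \eqref{vir} and Lemma \ref{lem.force}(b),
\[
\frac d{dt}\cM_h(u)\ge2(q_1-q_0)\int hr^{-2}|u|^2-Ca(R_1)^{-2}.
\]
Since $|\cM_h(u)|\les1$, averaging over $[0,T_1]$ gives
\[
\mu\les\eps^{-2}a(s_1/\eps)^2\big(a(R_1)^{-2}+T_1^{-1}\big).
\]
By Lemma \ref{lem.wkb}, $\sqrt\eps\log a(R_1)^2\to\pi q_0/\sqrt{E_1}$. So $T_1^{-1}\le a(R_1)^{-2}$ for small $\eps$. The same lemma then gives $\limsup\sqrt\eps\log\mu\le-2I(q_0,E_1)$. This contradicts \eqref{mulow} and proves Theorem \ref{thm.life}.\qed

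\appendix
\section{The branch of ground states and its continuation}

Here we prove Lemma \ref{lem.branch}. Let $L_\nu=-\Delta+\Phi-\Lambda_\nu$, so that $L_{-\omega}=L$.

\begin{lemma}\label{lem.coer}
For $\nu$ near $-\omega$ and all $f\in H^1$,
\[
\la f,L_\nu f\ra+|\la Q,f\ra|^2\gtrsim\|f\|_X^2,\qquad\la f,(L_\nu+2K)f\ra\gtrsim\|f\|_X^2 .
\]
\end{lemma}

\begin{proof}
For $\nu>0$ we have $\Lambda_\nu\le(1-\delta)q/r$. Hence $\Phi-\Lambda_\nu\gtrsim\omega+\jx^{-1}$ outside a fixed ball $\{r\le R\}$, uniformly for $\nu$ near $-\omega$. Therefore
\[
\la f,L_\nu f\ra\ge c\|f\|_X^2-C\|f\|_{L^2(r\le R)}^2 .
\]
If the first inequality fails, there are $\nu_j\to-\omega$ and $\|f_j\|_X=1$ for which its left side has nonpositive upper limit. By the last display, a weak limit $f$ of $f_j$ is nonzero. By Fatou's lemma, $\la f,Lf\ra+|\la Q,f\ra|^2\le0$. Since $\la f,Lf\ra=\int Q^2|\nabla(f/Q)|^2$, this is impossible. The second inequality is proved in the same way, using $\la Q,KQ\ra>0$.
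\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.branch}]
The coercivity of $L$ is the case $\nu=-\omega$ of Lemma \ref{lem.coer}. By that lemma and the Lax--Milgram theorem, the equation $(L_\nu+2K)f=F$ has a unique solution in the form domain, and
\begin{equation}\label{weighted}
\|\jx^jf\|_X\le C_j\|\jx^{j+1/2}F\|,\qquad j=0,\tfrac12,1,\dots
\end{equation}
uniformly in $\nu$. Indeed, the case $j=0$ is immediate. For $j>0$ we test with bounded truncations of $\jx^{2j}f$. The commutator terms are $O(\|\jx^{j-1}f\|^2+\|f\|_X^2)$, and they are controlled by the case $j-\frac12$.

For real radial $p=Q+\xi$, the equation $H[p]p=\Lambda_\nu p$ reads
\[
(L_\nu+2K)\xi=(\omega+\Lambda_\nu)Q-G(\xi^2)(Q+\xi)-2G(Q\xi)\xi .
\]
By Hardy's inequality,
\begin{equation}\label{Gfg}
|G(fg)|\les\jx^{-1}\|\la y\ra f\|\,\|\nabla g\| .
\end{equation}
By \eqref{weighted} and \eqref{Gfg}, a contraction in the norm $\|\jx^{25}\cdot\|_X$ gives a solution of size $O(|\nu+\omega|)$. The function $\partial_\nu\Lambda_\nu(x)$ is bounded and continuous in $\nu$. So the difference quotients of $\xi$ are bounded for $\|\jx^{23}\cdot\|_X$, and by dominated convergence they converge for $\|\jx^{21}\cdot\|_X$ to a continuous derivative. At $\nu=-\omega$ the derivative is $(L+2K)^{-1}Q$. Thus $\kappa=2\la Q,(L+2K)^{-1}Q\ra>0$, which proves (a).

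Let $p$ be either $p_\nu$ or a function as in (c). By Lemma \ref{lem.coer} and \eqref{Gfg}, the operator $H[p]-\Lambda_\nu$ is positive definite on $Q^\perp$. It annihilates $p$, and $p\notin Q^\perp$. So it is nonnegative with kernel $\mathbb Cp$. Then $|p|$ also lies in the kernel, and $\la Q,p\ra>0$ gives $p=|p|$. By Harnack's inequality $p>0$.

If $\nu\le0$, the identity \eqref{F} holds with $p$ and $-\nu$ in place of $Q_N$ and $\omega_N$. It shows that $p$ is, up to a phase, the unique minimizer of $\cE(u)-\nu\|u\|^2$ on $H^1$. This proves (b) and (c).
\end{proof}

\end{document}
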